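\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\lov}{lov}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\e{\epsilon}
\def\htop{\mathbf{h}_{top}}

\title{Semi-continuity of Entropy for Almost Every $C^r$ Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
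For a $C^\infty$ map of a closed manifold, theorems of Yomdin and Newhouse show that Shub's entropy conjecture holds and that a measure of maximal entropy exists. For a $C^r$ map $f$ in dimension $d$, their estimates have an error $dR(f)/r$, where $R(f)$ is the growth rate of the derivative. We show that, in every dimension, this error disappears for almost every $C^r$ map once the entropy exceeds $2dR(f)/r$. Here ``almost every'' is meant in the sense of prevalence. Above this threshold the entropy function is upper semi-continuous, a measure of maximal entropy exists, the topological entropy equals the growth rate of volume, and the entropy conjecture holds. Moreover, convergence of entropy forces convergence of the sum of the positive Lyapunov exponents. The proof combines an averaging argument for orbit segments that visit some small ball only once with a compression argument for those that do not.
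\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper, $M$ is a closed, connected $C^\infty$ manifold of dimension $d\geq1$, and $f:M\to M$ is a $C^r$ map, where $r\geq 2$ is an integer or $r=\infty$. The map need not be invertible. We write $\M(f)$ for the Choquet simplex of invariant Borel probability measures, $h:\M(f)\to[0,\infty)$ for the entropy function, and $\htop(f)=\sup h$ for the topological entropy. We also set
\begin{equation*}
R(f)=\lim_n\frac1n\log^+\max_{x}\|D_xf^n\|.
\end{equation*}

The function $h$ is the increasing limit of the entropies seen at finer and finer scales. Downarowicz's entropy structure \cite{D} records the manner of this convergence, and it governs the symbolic extensions of the system \cite{BD}. The failure of uniform convergence is graded by a countable ordinal, the order of accumulation of entropy. Burguet and McGoff \cite{BM} proved that every countable ordinal occurs for some topological dynamical system.

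Infinite smoothness removes this whole hierarchy. If $f$ is $C^\infty$, then the convergence is uniform \cite{Buz1,D}, the function $h$ is upper semi-continuous, and there is a measure of maximal entropy \cite{N2}. Furthermore, Yomdin \cite{Y} showed that $f$ satisfies the inequality conjectured by Shub \cite{S},
\begin{equation}\label{shub}
\htop(f)\geq\log\spr(f),
\end{equation}
where $\spr(f)$ is the spectral radius of the action of $f$ on real homology.

For finite $r$, the same methods give the semi-continuity of $h$ and the inequality (\ref{shub}) only up to an error $dR(f)/r$, and finite smoothness does allow new behavior. Misiurewicz \cite{Mis} and Buzzi \cite{Buz2} constructed $C^r$ diffeomorphisms with no measure of maximal entropy. Downarowicz and Newhouse \cite{DN} found open sets of $C^r$ diffeomorphisms in which non-uniform convergence is generic. A counterexample to (\ref{shub}) in class $C^1$ has recently been announced \cite{O}. The worst case for symbolic extensions is now understood: Luo and Yang \cite{LY} proved that they exist for all $r>1$ in all dimensions, and Tang and Li \cite{TL} obtained the sharp bound on their entropy. These results leave open what happens for a map chosen at random.

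\begin{ques}\label{mainQues}
Do the theorems of Yomdin and Newhouse hold, with no error term, for almost every $C^r$ map?
\end{ques}

We understand ``almost every'' in the sense of prevalence \cite{HSY,HK} (Definition \ref{prevDef}). Concretely, we construct one random $C^\infty$ perturbation, as small as desired, such that the conclusions below hold almost surely after it is applied to \textit{any} given $C^r$ map. Since diffeomorphisms form an open subset of $C^r(M,M)$, the conclusions also hold for almost every $C^r$ diffeomorphism.

We answer Question \ref{mainQues} affirmatively, in every dimension, above the threshold
\begin{equation*}
\theta=\theta(f)=\frac{2dR(f)}{r}\qquad(\theta=0\text{ if }r=\infty).
\end{equation*}
Let $\cP_\mu$ be the ergodic decomposition of $\mu$, and define the truncated entropy function by
\begin{equation*}
h^\theta(\mu)=\int\max\bigl(h(\nu),\theta\bigr)\,d\cP_\mu(\nu).
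\end{equation*}
Following Gromov \cite{G2}, let $\lov(f)$ be the upper exponential growth rate of the $d$-dimensional volume of $\{(x,fx,\dots,f^nx):x\in M\}\subset M^{n+1}$.

\begin{thm}\label{mainThm}
For almost every $f$ in $C^r(M,M)$,
\begin{enumerate}
\item $h^\theta$ is upper semi-continuous on $\M(f)$;
\item $\htop(f)\leq\lov(f)\leq\max\bigl(\htop(f),\,\frac12(\htop(f)+\theta)\bigr)$.
\end{enumerate}
\end{thm}

In particular, $h$ itself is upper semi-continuous at each measure whose ergodic components have entropy at least $\theta$.

\begin{cor}\label{mainCor}
There is a constant $c_M>0$, depending only on $M$, such that the following statements hold for almost every $f$ in $C^r(M,M)$.
\begin{enumerate}
\item If $\htop(f)>\theta$, then $f$ has a measure of maximal entropy. More generally, every continuous function $\varphi$ whose pressure exceeds $\theta+\max_{\mu\in\M(f)}\int\varphi\,d\mu$ has an equilibrium state.
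\item If $\htop(f)\geq\theta$ or $\log\spr(f)\geq\theta$, then $\htop(f)=\lov(f)\geq\log\spr(f)$.
\item If $R(f)\leq c_Mr$, then $f$ satisfies the entropy conjecture (\ref{shub}).
\end{enumerate}
\end{cor}

The closest earlier results are due to Burguet, who proved that every $C^r$ interval map \cite{Bur1} and every $C^r$ surface diffeomorphism \cite{Bur2} with $\htop(f)>R(f)/r$ has a measure of maximal entropy. In dimension four no threshold of this order works for \textit{every} map (Example \ref{productEx}), so an exceptional set is unavoidable in Corollary \ref{mainCor} (1). We assume no hyperbolicity, and we allow zero Lyapunov exponents and critical points.

The proof also controls the exponents. Let $\Lambda(\mu)$ be the integrated sum of the positive Lyapunov exponents of $\mu$.

\begin{thm}\label{expThm}
Almost every $f$ in $C^r(M,M)$ has the following property. Suppose that for some $\beta>0$, almost every ergodic component of $\mu\in\M(f)$ has entropy at least $\theta+\beta$. If $\nu_k\to\mu$ in $\M(f)$ and $h(\nu_k)\to h(\mu)$, then $\Lambda(\nu_k)\to\Lambda(\mu)$.
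\end{thm}

When $r=\infty$, this theorem applies to every ergodic measure of positive entropy. Continuity of this kind was discovered by Buzzi, Crovisier, and Sarig \cite{BCS} for $C^\infty$ surface diffeomorphisms. Burguet, Liao, and Tong \cite{BLT} proved it for $C^\infty$ diffeomorphisms in any dimension under an entropy gap condition, which they showed to be sharp. For almost every map no such gap is needed. In Corollary \ref{faceCor} we deduce that if $\htop(f)>\theta$, then the entropy structure of a typical $f$, restricted to the measures of maximal entropy, has order of accumulation zero.

We do not settle Question \ref{mainQues} below the threshold. Since $\htop(f)\leq dR(f)$, the hypothesis $\htop(f)>\theta$ requires $r\geq3$, and it becomes weaker as $r$ grows.

Let us describe the proof. The error in Yomdin's estimate appears when two orbit segments are joined in a very degenerate way. If the junction lies in a small ball that the orbit visits only once, then a random translation inside this ball decouples the two segments, and volumes multiply up to a subexponential factor (Lemma \ref{cutLem}). If there is no such ball, then the orbit essentially does everything twice. It can then be described with half the usual amount of information (Lemma \ref{recLem}), and this saving pays for Yomdin's error when the entropy is at least $\theta$. An induction on the length of the orbit combines the two cases (Theorem \ref{upperThm}).

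Several ingredients come from elsewhere. Perturbation at non-recurrent points is central to the work of Kaloshin and Hunt on prevalent periodic orbits \cite{KH}. The parsing in Lemma \ref{recLem} is in the manner of Ziv and Lempel \cite{ZL}. The induction starts from Lemma \ref{volLem}, which is a crude variant of the covering estimate of Luo and Yang \cite{LY} and is proved by their method in Appendix \ref{volApp}.

\section{Preliminaries}

\subsection{Notation}

Fix a smooth embedding $M\subset\R^N$. We use the induced Riemannian metric, its volume $dx$, and the Euclidean distance $|x-y|$. Let $\pi:O\to M$ be the smooth projection of an open tubular neighborhood $O$ onto $M$. Fix also a countable dense subset $\D$ of the space of continuous real functions on $M$. The supremum norm of a function $g$ is $\|g\|$.

Given $f$, we write $x_i=f^ix$ and $S_ng(x)=\sum_{i<n}g(x_i)$. The empirical measure $\frac1n\sum_{i<n}\delta_{x_i}$ is denoted $e_n(x)$. Neighborhoods of measures are weak* neighborhoods in the space of all probability measures on $M$. Let
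\begin{equation*}
d_n(x,y)=\max_{0\leq i\leq n}|x_i-y_i|,\qquad B_n(x,\eta)=\{y:d_n(x,y)\leq\eta\},
\end{equation*}
and let $L\geq1$ be a Lipschitz constant for $f$. For a finite partition $\Q$, let $\Q^n$ be the set of non-empty atoms of $\bigvee_{i<n}f^{-i}\Q$.

\subsection{Harmonic Functions and Subadditive Sequences}

As in \cite{BM}, the \textbf{harmonic extension} of a bounded Borel function $g$ on the ergodic measures is $g^{har}(\mu)=\int g\,d\cP_\mu=\int g(\mu_x)\,d\mu(x)$, where $\mu_x$ is the ergodic component of $x$. By uniqueness of the ergodic decomposition, $\int g^{har}dm=g^{har}(\mu)$ for every probability $m$ on $\M(f)$ with barycenter $\mu$. The functions $h$ and $\Lambda$ are the harmonic extensions of their restrictions to the ergodic measures. We abbreviate upper semi-continuous to u.s.c.

The next lemma passes from ergodic to general measures by an argument of Downarowicz and Maass \cite{DM}.

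\begin{lem}\label{passLem}
Let $g_1,g_2$ be bounded Borel functions on the ergodic measures, and let $V:\M(f)\to[-\infty,\infty)$ be u.s.c. Suppose $g_1\leq V$ on the ergodic measures and $V\leq g_2^{har}$ on $\M(f)$. If $\nu_k\to\mu$ in $\M(f)$, then $\limsup_kg_1^{har}(\nu_k)\leq g_2^{har}(\mu)$.
\end{lem}
\begin{proof}
Pass to a subsequence that realizes the limit superior and along which $\cP_{\nu_k}$ converges to a probability $m$ on $\M(f)$. The barycenter of $m$ is $\mu$, and
\begin{equation*}
\lim_kg_1^{har}(\nu_k)\leq\limsup_k\int V\,d\cP_{\nu_k}\leq\int V\,dm\leq\int g_2^{har}\,dm=g_2^{har}(\mu).\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{subLem}
Let $g_n\geq0$ be continuous functions with $g_{a+b}\leq g_a+g_b\circ f^a$. Then $g_n\leq S_n(g_q/q)+2q\|g_1\|$ for all $n,q\geq1$.
\end{lem}
\begin{proof}
For $0\leq s<q$, cut $[0,n)$ at the times congruent to $s$ modulo $q$. This gives $g_n\leq2q\|g_1\|+\sum_{i<n,\,i\equiv s}g_q\circ f^i$. Now average over $s$.
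\end{proof}

We will use one half of Katok's entropy formula, whose proof does not require invertibility.

\begin{thm}[\cite{K}]\label{katok}
Let $\nu$ be ergodic and $\e>0$. For every small enough $\eta>0$ and all large $n$, each set of $\nu$-measure at least $\frac12$ contains at least $e^{(h(\nu)-\e)n}$ points at mutual $d_n$-distance greater than $2\eta$.
\end{thm}

\subsection{Prevalence}

A subset of a complete metric linear space is \textbf{shy} if it lies in a Borel set all of whose translates are null for some fixed compactly supported Borel probability measure \cite{HSY}. Shy sets have empty interior and are closed under countable unions. In finite dimensions they are exactly the Lebesgue null sets.

\begin{defn}\label{prevDef}
A property holds for \textbf{almost every} $f$ in $C^r(M,M)$ if the set of $F$ in $C^r(M,\R^N)$ such that $F(M)\subset O$ and $\pi\circ F$ does not have the property is shy.
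\end{defn}

\subsection{Volume of the Space of Orbits}

For a given $n$, write $\hat x=(x_0,\dots,x_n)\in\R^{N(n+1)}$. The Jacobian of the embedding $x\mapsto\hat x$ is
\begin{equation*}
J_n(x)=\det\Bigl(\sum_{i=0}^n(D_xf^i)^*D_xf^i\Bigr)^{1/2}.
\end{equation*}
Thus $\vol_n(Z)=\int_ZJ_n\,dx$ is the $d$-dimensional volume of $\{\hat x:x\in Z\}$, and $\lov(f)=\limsup_n\frac1n\log\vol_n(M)$. For $n\geq1$, keeping only the terms $i=0$ and $i=n$ shows that
\begin{equation}\label{wedge}
J_n(x)\geq\max_{0\leq k\leq d}\|\wedge^kD_xf^n\|\geq1.
\end{equation}
On the other hand, Hadamard's inequality gives $J_n(x)^2\leq\prod_j\sum_i|D_xf^i(w_j)|^2$ for any orthonormal basis $(w_j)$ of $T_xM$. Choosing a basis adapted to the Oseledets flag, we conclude that for every $\mu$ in $\M(f)$,
\begin{equation}\label{lyap}
\lim_n\frac1n\log J_n(x)=\Lambda(\mu_x)\quad\text{for $\mu$-almost every }x.
\end{equation}

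Derivatives of order greater than two enter our arguments only through the reparametrization theorem of Yomdin and Gromov, in the form used by Buzzi to bound the tail entropy.

\begin{thm}[\cite{Y,G1,Buz1}]\label{yomdin}
Let $f$ be $C^r$ and $\e>0$. There exist $\eta>0$ and $C$ such that for all $x$ and $n$, the set $B_n(x,\eta)$ is covered by the images of at most $Ce^{(dR(f)/r+\e)n}$ maps $\phi:[0,1]^d\to M$ for which $f^i\circ\phi$ is $1$-Lipschitz for all $0\leq i\leq n$.
\end{thm}

Each such image has $\vol_n$-measure at most $(n+1)^{d/2}$. Hence for every $\e>0$ there exist $\eta>0$ and $C$ such that
\begin{equation}\label{yomdinVol}
\vol_n(Z)\leq Ce^{(\theta/2+\e)n}\quad\text{for all $n$ and all Borel $Z$ of $d_n$-diameter at most }\eta.
\end{equation}

\section{Basic Constructions}

\subsection{The Linearized Orbit Operator}

Following Luo and Yang \cite{LY}, define
\begin{equation*}
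\cL=\cL_{x,n}:\bigoplus_{i=0}^nT_{x_i}M\to\bigoplus_{i=1}^nT_{x_i}M,\qquad(\cL v)_{i+1}=v_{i+1}-D_{x_i}f(v_i).
\end{equation*}
This operator is surjective, so it has a $d$-dimensional kernel and $nd$ positive singular values $\sigma_1,\dots,\sigma_{nd}$. For $0\leq\tau\leq1$, let
\begin{equation*}
J_n^\tau(x)=\det(\cL\cL^*+\tau^2I)^{1/2}.
\end{equation*}

\begin{lem}\label{detLem}
We have $J_n^0=J_n$, and $J^\tau_{a+b}(x)\leq J_a^\tau(x)J_b^\tau(x_a)$ for all $\tau$.
\end{lem}
\begin{proof}
The identity also appears in \cite{TL}. Let $Bv=(D_xf^i(v))_{i=1}^n$, and let $T$ be the restriction of $\cL$ to $\{v_0=0\}$. Then $\det T=1$ and $\cL=T\,(-B\;\;I)$. Therefore $\det(\cL\cL^*)=\det(I+BB^*)=\det(I+B^*B)=J_n^2$.

The two diagonal blocks of $\cL_{x,a+b}\cL_{x,a+b}^*$ are $\cL_{x,a}\cL_{x,a}^*$ and $\cL_{x_a,b}\cL_{x_a,b}^*$. The second claim is thus Fischer's inequality for positive definite matrices.
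\end{proof}

The total contribution of the small singular values is measured by
\begin{equation*}
\Omega_n^\tau(x)=\log\frac{J_n^\tau(x)}{J_n(x)}=\frac12\sum_{i=1}^{nd}\log\Bigl(1+\frac{\tau^2}{\sigma_i^2}\Bigr)\geq0.
\end{equation*}
Together with (\ref{lyap}), the next lemma shows that this quantity is small along the typical orbits of a fixed measure.

\begin{lem}\label{lambdaLem}
For every $\mu$ in $\M(f)$ and $\e>0$, there exist $\tau\in(0,1]$, $\lambda\in\D$, and an integer $A\geq0$ such that
\begin{equation*}
\int|\lambda(x)-\Lambda(\mu_x)|\,d\mu(x)<\e\quad\text{and}\quad\log J_n^\tau\leq S_n\lambda+A\ \text{ on $M$ for all }n.
\end{equation*}
\end{lem}
\begin{proof}
By Kingman's theorem, $\frac1q\log J_q^\tau$ converges in $L^1(\mu)$ to a function $\Lambda^\tau(x)\geq\Lambda(\mu_x)$, and $\int\Lambda^\tau d\mu=\inf_q\frac1q\int\log J_q^\tau\,d\mu$. Exchanging the infima over $q$ and $\tau$ and using (\ref{lyap}), we get $\inf_{\tau>0}\int\Lambda^\tau d\mu=\Lambda(\mu)$. So for suitable $\tau>0$ and $q$, the function $g=\frac1q\log J_q^\tau$ is at distance less than $\e/2$ from $\Lambda(\mu_x)$ in $L^1(\mu)$. Choose $\lambda\in\D$ with $g\leq\lambda\leq g+\e/2$, and apply Lemma \ref{subLem}.
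\end{proof}

For the rest of the paper, let $K=5d+21$. The following lemma is proved in Appendix \ref{volApp}.

\begin{lem}[Volume Lemma]\label{volLem}
Let $f$ be $C^2$ and $\tau\in(0,1]$.
\begin{enumerate}
\item There are constants $C_0\geq1$ and $c_0>0$ such that if $\Omega_n^\tau(x)\leq s$ and $\delta=\tau e^{-s}/(2C_0)$, then
\begin{equation*}
c_0\delta^d\leq\vol_n(B_n(x,\delta))\leq\bigl(4\sqrt{n+1}\bigr)^d.
\end{equation*}
\item For every $\e>0$ there exist $\eta>0$ and $C$ such that for all $n\geq1$ and all Borel sets $Z$ of $d_n$-diameter at most $\eta$,
\begin{equation*}
\int_ZJ_n\,e^{-K\Omega_n^\tau}\,dx\leq Ce^{\e n}.
\end{equation*}
\end{enumerate}
\end{lem}

\subsection{Compression of Recurrent Orbit Segments}

We first produce a continuous function whose Birkhoff sums serve as code lengths for itineraries.

\begin{lem}\label{codeLem}
For every $\mu$ in $\M(f)$ and all $\e,\eta>0$, there exist a finite Borel partition $\Q$ of diameter at most $\eta$, a continuous function $c\geq0$, and a constant $C_1\geq1$ such that $\int(c(x)-h(\mu_x))^+\,d\mu(x)<\e$ and
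\begin{equation}\label{kraft}
\sum_{Q\in\Q^k}\sup_Qe^{-S_kc}\leq C_1\quad\text{for all }k\geq1.
\end{equation}
\end{lem}
\begin{proof}
Choose $\Q$ of diameter at most $\eta$ with $\mu$-null boundaries. For $Q\in\Q^q$, let $p(Q)=\frac12(\mu(Q)+1/|\Q^q|)$, which defines a probability vector. Let $c_q(x)=-\frac1q\log p(\Q^q(x))\geq0$. By the Shannon-McMillan-Breiman theorem, $-\frac1q\log\mu(\Q^q(x))$ converges in $L^1(\mu)$ to $h(\mu_x,\Q)\leq h(\mu_x)$. We may therefore fix $q$ with $\int(c_q(x)-h(\mu_x))^+d\mu<\e/2$. Since $c_q$ is bounded and continuous at $\mu$-almost every point, there is a continuous $c\geq c_q$ with $\int(c-c_q)\,d\mu<\e/2$.

By the inequality of arithmetic and geometric means,
\begin{equation*}
e^{-S_kc(x)}\leq\prod_{0\leq i\leq k-q}p(\Q^q(x_i))^{1/q}\leq\frac1q\sum_{s=0}^{q-1}\ \prod_{\substack{0\leq i\leq k-q\\ i\equiv s\ (\mathrm{mod}\ q)}}p(\Q^q(x_i)).
\end{equation*}
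The right side is constant on each atom of $\Q^k$. For fixed $s$, the blocks $[i,i+q)$ in the product are disjoint and omit at most $2q$ times in $[0,k)$. So the sum of this product over $\Q^k$ is at most $C_1=|\Q|^{2q}$.
\end{proof}

\begin{defn}
Let $j(n)=\lceil\sqrt n\,\rceil$ and $\rho_n=5\cdot2^{-j(n)}$. A time $a\in[0,n)$ is \textbf{isolated} for $(x,n)$ if $|x_i-x_a|>\rho_n$ for all $i\in[0,n)$ with $i\neq a$. For $0<\kappa<\frac14$, let $\mathcal R_n(\kappa)$ be the set of $x$ such that no time in $[\kappa n,(1-\kappa)n]$ is isolated for $(x,n)$.
\end{defn}

On $\mathcal R_n(\kappa)$, the function $c$ in (\ref{kraft}) can essentially be replaced by $c/2$.

\begin{lem}[Recurrence Lemma]\label{recLem}
Let $\eta$, $\Q$, and $c$ be as in Lemma \ref{codeLem}. For all large $n$, the set $\mathcal R_n(\kappa)$ has a finite partition into Borel sets $Z$ of $d_n$-diameter at most $2L\eta$ such that
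\begin{equation*}
\sum_Z\sup_Ze^{-\frac12S_nc}\leq\exp\bigl(\kappa\|c\|n+o(n)\bigr).
\end{equation*}
\end{lem}
\begin{proof}
Let $s=\lfloor n^{1/3}\rfloor$. For $x\in\mathcal R_n(\kappa)$, form a graph on $\{0,\dots,n-1\}$ by joining distinct times $i$ and $i'$ when $|x_i-x_{i'}|\leq\rho_n$. Let $i^*$ denote the least element of the connected component of $i$. Then $|x_i-x_{i^*}|\leq n\rho_n$.

Read the times from left to right, starting at $i=0$. If $i^*=i$, declare $i$ \textit{explicit} and move to $i+1$. If $i^*<i$, record the pair $(i,i^*)$ and move to $i+s$. Stop on reaching or passing $n$. The list of recorded pairs is the \textit{pattern} of $x$. It has at most $n/s+1$ entries, so there are at most $(n^2+1)^{n/s+1}=e^{o(n)}$ patterns. The pattern determines the set $X$ of explicit times, which is a union of at most $n/s+2$ intervals. We partition $\mathcal R_n(\kappa)$ according to the pattern and the atoms $\Q(x_i)$, $i\in X$.

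Let $x$ and $y$ lie in the same set $Z$ of this partition, and put $\zeta=2L^sn\rho_n$. We claim that $|x_m-y_m|\leq\eta+m\zeta$ for $m<n$. This is clear if $m$ is explicit. Otherwise $m=i+k$ for a recorded pair $(i,i^*)$ and some $0\leq k<s$. Then $|x_m-x_{i^*+k}|\leq\zeta/2$, and likewise for $y$. As $i^*+k<m$, the claim follows by induction. Since $n\zeta\to0$, the $d_n$-diameter of $Z$ is at most $2L\eta$ for large $n$.

Each component of the graph contains at most one explicit time. Let $\omega$ be the modulus of continuity of $c$. If $i$ lies in a component $\Gamma$ with at least two elements, then, because $c\geq0$,
\begin{equation*}
c(x_i)\leq\frac12\sum_{i'\in\Gamma}c(x_{i'})+\omega(n\rho_n).
\end{equation*}
The components with one element are the isolated times, and there are at most $2\kappa n+2$ of them. Hence
\begin{equation*}
\sum_{i\in X}c(x_i)\leq\frac12S_nc(x)+(\kappa n+1)\|c\|+n\,\omega(n\rho_n).
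\end{equation*}
Finally, apply (\ref{kraft}) on each interval of $X$. It shows that the sum of $\sup_Z\exp(-\sum_{i\in X}c(x_i))$ over the sets $Z$ with a given pattern is at most $C_1^{n/s+2}=e^{o(n)}$. Summing over the patterns proves the lemma.
\end{proof}

\subsection{The Random Perturbation}

Fix a smooth function $\chi:\R^N\to[0,1]$ that equals $1$ on $\{|x|\leq2\}$ and vanishes on $\{|x|\geq3\}$. For each $j\geq1$, let $\{z_{j,k}\}_k$ be a maximal $2^{-j}$-separated subset of $M$. It has $O(2^{jd})$ elements. Let $\chi_{j,k}(x)=\chi(2^j(x-z_{j,k}))$ and $\delta_j=\delta_0\exp(-j^{6/5})$, where $\delta_0>0$ is arbitrary. Define
\begin{equation*}
\xi=\sum_{j\geq1}\sum_kv_{j,k}\,\chi_{j,k},
\end{equation*}
where the vectors $v_{j,k}$ are independent and uniformly distributed in $[-\delta_j,\delta_j]^N$. For each $m$, the $C^m$ norm of the $j$-th inner sum is $O(\delta_j2^{j(m+d)})$, which is summable. Thus the law $\PP$ of $\xi$ is a compactly supported probability measure on $C^\infty(M,\R^N)$, and its support shrinks to $0$ with $\delta_0$.

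\begin{defn}
A \textbf{weight} is a sequence of positive continuous functions $(f,x)\mapsto W_n^f(x)$ on $C^1(M,M)\times M$, with $W_0=1$, such that
\begin{enumerate}
\item $W^f_{a+b}(x)\leq W_a^f(x)W_b^f(f^ax)$;
\item $W_n^g(x)=W_n^f(x)$ whenever $g=f$ on a neighborhood of $\{x,\dots,f^{n-1}x\}$.
\end{enumerate}
Omitting $f$ from the notation, we let $I_n=\int_MW_n\,dx$. We let $I_{n,a}$ be the integral of $W_n$ over the set of $x$ such that $a$ is isolated for $(x,n)$.
\end{defn}

\begin{lem}[Cutting Lemma]\label{cutLem}
Let $O'\subset O$ be compact. There is a constant $C$ such that for every $F$ in $C^1(M,\R^N)$, every weight, and all $a,b\geq0$ with $n=a+b+1$,
\begin{equation*}
\int_{\{(F+\xi)(M)\subset O'\}}\frac{I_{n,a}}{\|W_1\|\,I_aI_b}\,d\PP(\xi)\leq C\,2^{j(n)d}\,\delta_{j(n)}^{-N},
\end{equation*}
where the integrand is evaluated at $f=\pi\circ(F+\xi)$.
\end{lem}
\begin{proof}
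Let $j=j(n)$, and let $B_k$ be the closed ball of radius $3\cdot2^{-j}$ about $z_{j,k}$. Define
\begin{align*}
X_k&=\{x:x_0,\dots,x_{a-1}\notin B_k\text{ and }|x_a-z_{j,k}|\leq2^{-j}\},\\
Y_k&=\{y:y_0,\dots,y_{b-1}\notin B_k\}.
\end{align*}
Suppose $a$ is isolated for $(x,n)$, and choose $k$ with $|x_a-z_{j,k}|\leq2^{-j}$. No other point $x_i$ with $i<n$ lies in $B_k$, so $x\in X_k$ and $x_{a+1}\in Y_k$. By property (1) of a weight,
\begin{equation*}
I_{n,a}\leq\|W_1\|\sum_kH_k,\qquad H_k=\int_{X_k}W_a(x)\,(\mathbf 1_{Y_k}W_b)(x_{a+1})\,dx.
\end{equation*}

Fix $k$, and condition on all the coefficients of $\xi$ except $v=v_{j,k}$. Write $F+\xi=F'+v\chi_{j,k}$, and let $\Upsilon$ be the set of $v\in[-\delta_j,\delta_j]^N$ for which this map sends $M$ into $O'$. As $v$ varies in $\Upsilon$, the map $f$ does not change on the open set $M\setminus B_k$. Consequently the sets $X_k$ and $Y_k$, the map $x\mapsto x_a$ on $X_k$, and, by property (2), the functions $\mathbf 1_{X_k}W_a$ and $\mathbf 1_{Y_k}W_b$ are all independent of $v\in\Upsilon$. Let $\alpha$ and $\beta$ be the integrals of these two functions. Then $I_a\geq\alpha$ and $I_b\geq\beta$ for every $v\in\Upsilon$.

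For $x\in X_k$ we have $\chi_{j,k}(x_a)=1$. So $x_{a+1}=\pi(F'(x_a)+v)$, with $F'(x_a)+v\in O'$. Since $\pi$ is a submersion, it sends Lebesgue measure on $O'$ to a measure bounded by $C'dx$, for a constant $C'$ depending on $O'$. Fubini's theorem now gives
\begin{equation*}
\int_\Upsilon H_k\,dv\leq C'\alpha\beta.
\end{equation*}
It follows that $\int_\Upsilon H_k/(I_aI_b)\,dv\leq C'$. (If $\alpha\beta=0$, then $H_k$ vanishes for almost every $v$.) It remains to divide by $(2\delta_j)^N$, integrate over the other coefficients, and sum over $k$.
\end{proof}

We apply this lemma to a countable family of weights. A \textbf{parameter} is a tuple $(t,\psi,\lambda,A)$, where $t\in[0,1]$ is rational, $\psi,\lambda\in\D$, and $A\geq0$ is an integer. Given a parameter and an integer $\ell\geq1$, let
\begin{equation*}
\Delta_n=S_n\lambda-\log J_n,\qquad G_n(x)=\max\sum_i\bigl(\Delta_{k_i}(x_{a_i})-A\bigr).
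\end{equation*}
The maximum is over all families, possibly empty, of disjoint intervals $[a_i,a_i+k_i)\subset[0,n)$ with $1\leq k_i\leq\ell$. Thus $G_n$ measures the loss of expansion that is visible within $\ell$ steps. Clearly $G_n\geq0$ and $G_{a+b}\geq G_a+G_b\circ f^a$. By Lemma \ref{detLem}, the formula
\begin{equation}\label{weight}
W_n=J_n^{1-t}\exp\bigl(-S_n\psi-(K+1)G_n\bigr)
\end{equation}
therefore defines a weight.

\begin{defn}
Let $\T$ be the set of $f$ in $C^1(M,M)$ with the following property. For each parameter there is an $n_0$ such that for all $n\geq n_0$, all $1\leq\ell\leq n$, and all $0\leq a<n$, the weight (\ref{weight}) satisfies
\begin{equation}\label{cutIneq}
I_{n,a}\leq\|W_1\|\,e^{n^{2/3}}I_a\,I_{n-a-1}.
\end{equation}
\end{defn}

It will be important that $n_0$ does not depend on $\ell$.

\begin{prop}\label{prevProp}
Almost every $f$ in $C^r(M,M)$ belongs to $\T$.
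\end{prop}
\begin{proof}
The quantities $I_n$ and $\|W_1\|$ are continuous in $f$, and $I_{n,a}$ is lower semi-continuous, so $\T$ is a Borel set. Fix $F\in C^r(M,\R^N)$, a compact set $O'\subset O$, and a parameter. Consider the event that $(F+\xi)(M)\subset O'$ and that (\ref{cutIneq}) fails at length $n$ for some $\ell\leq n$ and $a<n$. By Lemma \ref{cutLem} and Markov's inequality, its probability is at most
\begin{equation*}
Cn^2\,2^{j(n)d}\,\delta_{j(n)}^{-N}\,e^{-n^{2/3}}=\exp\bigl(-n^{2/3}+O(n^{3/5})\bigr).
\end{equation*}
This is summable. Apply the Borel-Cantelli lemma, and take a union over all parameters and over a countable exhaustion of $O$ by compact sets. We find that for every $F$, the set of $\xi$ with $(F+\xi)(M)\subset O$ and $\pi\circ(F+\xi)\notin\T$ is $\PP$-null.
\end{proof}

\section{Volume Growth Near an Invariant Measure}

\begin{defn}
For $t\in[0,1]$ and $\mu\in\M(f)$, let
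\begin{equation*}
V_t(\mu)=\inf_U\ \limsup_n\frac1n\log\int_{\{e_n(x)\in U\}}J_n(x)^{1-t}\,dx,
\end{equation*}
where $U$ ranges over the open neighborhoods of $\mu$.
\end{defn}

By its definition, $V_t:\M(f)\to[-\infty,\infty)$ is u.s.c. In this section we bound it from below for every map, and from above for maps in $\T$. The lower bound is a localized form of the inequalities of Przytycki \cite{P} and Newhouse \cite{N1}.

\begin{prop}\label{lowerProp}
If $f$ is $C^2$ and $\nu$ is ergodic, then $V_t(\nu)\geq h(\nu)-t\Lambda(\nu)$.
\end{prop}
\begin{proof}
Fix $\e>0$ and a neighborhood $U$ of $\nu$. Take $\tau,\lambda,A$ from Lemma \ref{lambdaLem}, applied to $\nu$. Shrinking $U$, we may assume that $\int\lambda\,dm<\Lambda(\nu)+\e$ for $m\in U$. Then
\begin{equation*}
J_n(y)\leq e^{(\Lambda(\nu)+\e)n+A}\quad\text{whenever }e_n(y)\in U.
\end{equation*}
There is a smaller neighborhood $U'$ of $\nu$ such that, for all small $\eta$, the conditions $e_n(x)\in U'$ and $y\in B_n(x,\eta)$ imply $e_n(y)\in U$.

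We have $\Omega_n^\tau\leq S_n\lambda+A-\log J_n$. By (\ref{lyap}) and the ergodic theorem, the set of $x$ with $e_n(x)\in U'$ and $\Omega_n^\tau(x)\leq\e n$ therefore has $\nu$-measure tending to $1$. By Theorem \ref{katok}, for small $\eta$ and large $n$ this set contains at least $e^{(h(\nu)-\e)n}$ points whose balls $B_n(x,\eta)$ are disjoint. By Lemma \ref{volLem} (1), for large $n$ each of these balls has $\vol_n$-measure at least a constant times $e^{-d\e n}$. Hence, for some constant $c'>0$,
\begin{equation*}
\int_{\{e_n\in U\}}J_n^{1-t}dx\geq c'\exp\bigl((h(\nu)-t\Lambda(\nu)-(d+2)\e)n\bigr).
\end{equation*}
As $U$ and $\e$ were arbitrary, the proposition follows.
\end{proof}

For ergodic $\nu$, define
\begin{equation*}
\Phi_t(\nu)=\max\Bigl(h(\nu)-t\Lambda(\nu),\ \frac{h(\nu)+\theta}2\Bigr).
\end{equation*}
The first term will account for orbit segments that can be cut, and the second for recurrent ones.

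\begin{thm}\label{upperThm}
Let $f\in\T$ be of class $C^r$. Then $V_t(\mu)\leq\Phi_t^{har}(\mu)$ for every $\mu$ in $\M(f)$ and every rational $t\in[0,1]$.
\end{thm}
\begin{proof}
Fix $\mu$, $t$, and $\e>0$. The proof has five stages.

\smallskip
\textbf{Stage 1: choice of the parameter.}
Take $\tau,\lambda,A$ from Lemma \ref{lambdaLem}. Then
\begin{equation}\label{DeltaLower}
\Delta_n\geq\Omega_n^\tau-A\geq-A.
\end{equation}
Choose $\eta>0$ so small that both (\ref{yomdinVol}) and Lemma \ref{volLem} (2) hold, with this $\e$, for sets of $d_n$-diameter at most $2L\eta$. Take $\Q$ and $c$ from Lemma \ref{codeLem}, and choose $0<\kappa<\frac14$ with $\kappa\|c\|\leq\e$. Finally, choose $\psi\in\D$ with
\begin{equation*}
0\leq\psi-\max\Bigl(c-t\lambda,\ \frac{c+\theta}2\Bigr)\leq\e.
\end{equation*}
Then $0\leq\psi(x)\leq\Phi_t(\mu_x)+(c(x)-h(\mu_x))^++|\lambda(x)-\Lambda(\mu_x)|+\e$, and so
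\begin{equation}\label{psiInt}
\int\psi\,d\mu<\Phi_t^{har}(\mu)+3\e.
\end{equation}
Let $n_0$ be given by the definition of $\T$ for the parameter $(t,\psi,\lambda,A)$. We use the weight (\ref{weight}), with an integer $\ell$ to be fixed in Stage 4.

\smallskip
\textbf{Stage 2: short segments.}
Let $1\leq n\leq\ell$. The single interval $[0,n)$ is allowed in the definition of $G_n$, so $G_n\geq\Delta_n-A$. Using $G_n\geq0$ and (\ref{DeltaLower}), we get $t\Delta_n\leq G_n+A$ and $G_n\geq\Omega_n^\tau-2A$. Since $\psi+t\lambda\geq c$,
\begin{equation*}
W_n=J_n\exp\bigl(t\Delta_n-S_n(\psi+t\lambda)-(K+1)G_n\bigr)\leq e^{(2K+1)A}\,e^{-S_nc}\,J_n\,e^{-K\Omega_n^\tau}.
\end{equation*}
The atoms of $\Q^n$ have $d_n$-diameter at most $L\eta$. Integrating over each atom with Lemma \ref{volLem} (2) and summing with (\ref{kraft}), we obtain
\begin{equation}\label{short}
I_n\leq C_2e^{\e n}\quad\text{for }1\leq n\leq\ell,
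\end{equation}
where $C_2$ does not depend on $\ell$.

\smallskip
\textbf{Stage 3: recurrent segments.}
For every $n$, the inequalities $J_n\geq1$, $G_n\geq0$, and $\psi\geq(c+\theta)/2$ give $W_n\leq J_ne^{-\frac12S_nc-\frac12\theta n}$. Apply (\ref{yomdinVol}) to each set of the partition in Lemma \ref{recLem}. The factor $e^{\theta n/2}$ cancels, leaving
\begin{equation}\label{recurrent}
\int_{\mathcal R_n(\kappa)}W_n\,dx\leq\exp\bigl(\e n+\kappa\|c\|n+o(n)\bigr)\leq e^{3\e n}\quad\text{for }n\geq n_1,
\end{equation}
where $n_1$ does not depend on $\ell$.

\smallskip
\textbf{Stage 4: the induction.}
Let $\gamma=\kappa^{3/4}+(1-\kappa)^{3/4}-1>0$. If $\kappa n\leq a\leq(1-\kappa)n$ and $b=n-a-1$, then by concavity
\begin{equation}\label{concave}
a^{3/4}+b^{3/4}\geq(1+\gamma)n^{3/4}-1.
\end{equation}
Put $E_n=\exp(4\e n-n^{3/4})$. Fix $\ell\geq\max(n_0,n_1,2/\kappa)$ so large that for all $n\geq\kappa\ell/2$,
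\begin{equation*}
C_2e^{\e n}\leq E_n,\qquad e^{3\e n}\leq\tfrac12E_n,\qquad n\|J_1\|\exp\bigl(n^{2/3}+1-\gamma n^{3/4}\bigr)\leq\tfrac12.
\end{equation*}
We claim that
\begin{equation}\label{allLengths}
I_n\leq E_n\quad\text{for all }n\geq\kappa\ell/2.
\end{equation}
For $n\leq\ell$ this follows from (\ref{short}). Let $n>\ell$, and assume the claim for smaller lengths. Every point outside $\mathcal R_n(\kappa)$ has an isolated time $a\in[\kappa n,(1-\kappa)n]$. For such $a$, both $a$ and $b=n-a-1$ lie in $[\kappa\ell/2,n)$. Note also that $\|W_1\|\leq\|J_1\|$. By (\ref{recurrent}), (\ref{cutIneq}), and (\ref{concave}),
\begin{align*}
I_n&\leq e^{3\e n}+\|J_1\|e^{n^{2/3}}\sum_{\kappa n\leq a\leq(1-\kappa)n}E_aE_{n-a-1}\\
&\leq\tfrac12E_n+n\|J_1\|\exp\bigl(n^{2/3}+1-\gamma n^{3/4}\bigr)E_n\leq E_n.
\end{align*}
This proves (\ref{allLengths}).

\smallskip
\textbf{Stage 5: removal of the weight.}
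By Lemma \ref{detLem}, the sequence $\Delta_n$ is superadditive. A family of $m$ disjoint intervals leaves at most $m+1$ gaps in $[0,n)$, and by (\ref{DeltaLower}) each gap contributes at least $-A$. Hence $G_n\leq\Delta_n+A$. With (\ref{lyap}), this gives
\begin{equation*}
\limsup_q\frac1q\int G_q\,d\mu\leq\int\lambda\,d\mu-\Lambda(\mu)<\e.
\end{equation*}
When $[0,a+b)$ is cut at $a$, at most one interval of a family is broken, and that interval contributes at most $\ell\|\lambda\|$. So $g_n=G_n+\ell\|\lambda\|$ is a subadditive sequence of non-negative continuous functions. Choose $q$ with $\frac1q\int g_q\,d\mu<\e$. By (\ref{psiInt}),
\begin{equation*}
U=\Bigl\{m:\ \frac1q\int g_q\,dm<\e,\ \int\psi\,dm<\Phi_t^{har}(\mu)+3\e\Bigr\}
\end{equation*}
is an open neighborhood of $\mu$. If $e_n(x)\in U$, then Lemma \ref{subLem} gives $G_n(x)\leq\e n+O(1)$. Therefore, by (\ref{weight}),
\begin{equation*}
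\int_{\{e_n\in U\}}J_n^{1-t}\,dx\leq I_n\exp\bigl((\Phi_t^{har}(\mu)+(K+4)\e)n+O(1)\bigr).
\end{equation*}
Now (\ref{allLengths}) yields $V_t(\mu)\leq\Phi_t^{har}(\mu)+(K+8)\e$. Since $K$ depends only on $d$, letting $\e\to0$ finishes the proof.
\end{proof}

\section{Entropy of Almost Every Map}

\subsection{Proofs of the Main Results}

By Proposition \ref{prevProp}, it suffices to treat $C^r$ maps $f$ in $\T$. We fix such a map.

\begin{proof}[Proof of Theorem \ref{mainThm}]
(1) Let $V=\max(V_0,\theta)$, which is u.s.c. By Proposition \ref{lowerProp}, $\max(h,\theta)\leq V$ on the ergodic measures. Since $\Phi_0\leq\max(h,\theta)$ and $\theta\leq h^\theta$, Theorem \ref{upperThm} gives $V\leq h^\theta$ on $\M(f)$. Now apply Lemma \ref{passLem} with $g_1=g_2=\max(h,\theta)$.

(2) For every ergodic $\nu$ we have $h(\nu)\leq V_0(\nu)\leq\lov(f)$, which gives the first inequality. Let $s$ be any number greater than the claimed upper bound. By Theorem \ref{upperThm}, $V_0<s$ on $\M(f)$. So $\M(f)$ is covered by finitely many open sets $U$ with $\int_{\{e_n\in U\}}J_n\,dx\leq e^{sn}$ for large $n$. Every limit of empirical measures of lengths tending to infinity is invariant. Hence, for large $n$, all the measures $e_n(x)$, $x\in M$, lie in the union of these sets. Thus $\lov(f)\leq s$.
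\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
(1) The function $\mu\mapsto h^\theta(\mu)+\int\varphi\,d\mu$ is u.s.c.\ and harmonic, so it attains its maximum at an ergodic measure $\nu$. This maximum is at least the pressure of $\varphi$, which exceeds $\theta+\int\varphi\,d\nu$. Therefore $h^\theta(\nu)=h(\nu)$, and $\nu$ is an equilibrium state. The first assertion is the case $\varphi=0$.

(2) For smooth $k$-forms $\omega$ and $\omega'$, the inequality (\ref{wedge}) bounds the $L^2$ inner product of $(f^n)^*\omega$ and $\omega'$ by a constant times $\vol_n(M)$. As $\omega$ and $\omega'$ range over an orthonormal basis of harmonic forms, these products are the matrix entries of the action of $f^n$ on cohomology. So $\log\spr(f)\leq\lov(f)$, and either hypothesis implies $\lov(f)\geq\theta$. By Theorem \ref{mainThm} (2), either $\lov(f)\leq\htop(f)$, or
\begin{equation*}
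2\lov(f)\leq\htop(f)+\theta\leq\htop(f)+\lov(f).
\end{equation*}
In both cases $\lov(f)=\htop(f)$.

(3) The characteristic polynomial of $f$ on homology is monic, has integer coefficients, and has degree depending only on $M$. Only finitely many such polynomials have all their roots in the disk of radius $2$. So there is a $c_M>0$ such that either $\spr(f)\leq1$ or $\log\spr(f)\geq2dc_M$. In the first case (\ref{shub}) is trivial. In the second case $R(f)\leq c_Mr$ gives $\log\spr(f)\geq\theta$, and (2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expThm}]
Choose a rational $t\in(0,1]$ with $t\,dR(f)\leq\beta/2$. Since $\Lambda\leq dR(f)$, we have $\Phi_t=h-t\Lambda$ at almost every ergodic component of $\mu$. Apply Lemma \ref{passLem} with $g_1=h-t\Lambda$, $V=V_t$, and $g_2=\Phi_t$, as permitted by Proposition \ref{lowerProp} and Theorem \ref{upperThm}. We obtain
\begin{equation*}
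\limsup_k\bigl(h(\nu_k)-t\Lambda(\nu_k)\bigr)\leq h(\mu)-t\Lambda(\mu).
\end{equation*}
Because $h(\nu_k)\to h(\mu)$, it follows that $\liminf_k\Lambda(\nu_k)\geq\Lambda(\mu)$. On the other hand, $\Lambda(\nu)=\inf_n\frac1n\int\log J_n\,d\nu$ is u.s.c.\ in $\nu$, so $\limsup_k\Lambda(\nu_k)\leq\Lambda(\mu)$.
\end{proof}

We now return to entropy structures, using the terminology of \cite{BM}.

\begin{cor}\label{faceCor}
For almost every $f$ in $C^r(M,M)$, if $\htop(f)>\theta$, then the measures of maximal entropy form a non-empty compact face of $\M(f)$ on which the entropy structure converges uniformly. In particular, the restriction of the entropy structure to this face has order of accumulation zero.
\end{cor}
\begin{proof}
Since $\htop(f)>\theta$, the measures of maximal entropy are exactly the points where $h^\theta$ takes its maximal value $\htop(f)$. They form a non-empty compact face by Theorem \ref{mainThm}, and $\Lambda$ is continuous on this face by Theorem \ref{expThm}.

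Let $\Lambda_q(\mu)=\frac1q\int\max_k\log^+\|\wedge^kD_xf^q\|\,d\mu$. Along the powers of two, these continuous functions decrease to $\Lambda$. By Dini's theorem, the convergence is uniform on the face. Luo and Yang \cite[Theorem B]{LY} proved that for a $C^2$ map there are numbers $\eta_q>0$ and $\e_q\to0$ such that
\begin{equation*}
h(\mu)-h(\mu,\Q)\leq\Lambda_q(\mu)-\Lambda(\mu)+\e_q
\end{equation*}
for all $\mu\in\M(f)$ and all finite partitions $\Q$ of diameter less than $\eta_q$. Let $h_k(\mu)$ be the infimum of $h(\mu,\Q)$ over partitions of diameter less than $1/k$. The sequence $(h_k)$ is an entropy structure \cite[Appendix A]{LY}, and we have shown that it converges uniformly on the face.
\end{proof}

\subsection{Necessity of the Exceptional Set}

The words ``almost every'' cannot be replaced by ``every'' in Theorem \ref{mainThm} (1) or Corollary \ref{mainCor} (1).

\begin{example}\label{productEx}
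Let $9\leq r<\infty$. By \cite{Buz2}, there is a $C^r$ diffeomorphism $g$ of a closed surface with no measure of maximal entropy. Let $T$ be a hyperbolic automorphism of the two-torus with entropy $a\geq R(g)$, and let $f=g\times T$. Then $d=4$ and $R(f)=a$, so
\begin{equation*}
\htop(f)=\htop(g)+a\geq R(f)>\frac{8R(f)}r=\theta(f).
\end{equation*}
The entropy of an $f$-invariant measure is at most the sum of the entropies of its two marginals, and this sum is strictly less than $\htop(g)+a$. Thus $f$ has no measure of maximal entropy. For $r>C$, the same example lies above any threshold of the form $CR(f)/r$.
\end{example}

\subsection{Open Questions}

The threshold is needed only in Stage 3 of the proof of Theorem \ref{upperThm}, where recurrent segments are estimated with no help from the perturbation. We do not know whether it reflects a real obstruction.

\begin{ques}
In arbitrary dimension and for finite $r$, does Theorem \ref{mainThm} hold with $\theta$ replaced by $0$?
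\end{ques}

Our estimates show that, above the threshold, entropy gained at fine scales is offset by entropy lost at coarse scales. They do not exclude such a gain. In particular, Corollary \ref{faceCor} concerns the restricted entropy structure, and it does not determine the symbolic extension entropy.

\begin{ques}
Is there a finite $r\geq2$ and a manifold $M$ for which the $C^r$ maps with non-zero order of accumulation of entropy form a set that is not shy? If so, which ordinals occur on such sets?
\end{ques}

\appendix

\section{Proof of Lemma \ref{volLem}}\label{volApp}

The idea of refining a cover through a sequence of scales, at a cost governed by the small singular values of $\cL$, is due to Luo and Yang \cite{LY}. Sharp covering estimates of this type are in \cite{LY,TL}. We need a statement about volume, with no attention to constants.

For $0<\sigma\leq1$, let $m(x,\sigma)$ be the number of positive singular values of $\cL=\cL_{x,n}$ that are less than $\sigma$. Let $E(x,\sigma)$ be the sum of the eigenspaces of $\cL^*\cL$ with eigenvalue less than $\sigma^2$. We regard it as a subspace of $\R^{N(n+1)}$, of dimension $d+m(x,\sigma)$. We claim that there is a $C_0\geq1$, depending only on $f$, such that for all $\delta>0$,
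\begin{equation}\label{cone}
\dist\bigl(\hat y-\hat z,\,E(x,\sigma)\bigr)\leq\frac{C_0\delta}\sigma\,|\hat y-\hat z|\quad\text{for }y,z\in B_n(x,\delta).
\end{equation}
Indeed, let $\Pi_x$ be the orthogonal projection onto $T_xM$. Since $M$ and $f$ are $C^2$, there is a $C$ such that for $y,z\in M$ within distance $\delta$ of $x\in M$,
\begin{equation*}
|(I-\Pi_x)(y-z)|\leq C\delta|y-z|,\qquad|fy-fz-D_xf\,\Pi_x(y-z)|\leq C\delta|y-z|.
\end{equation*}
Put $v=\hat y-\hat z$ and $\Pi=\bigoplus_i\Pi_{x_i}$. Applying these bounds at each time gives $|v-\Pi v|\leq C\delta|v|$ and $|\cL\Pi v|\leq C\delta|v|$. Since $\dist(\Pi v,E(x,\sigma))\leq|\cL\Pi v|/\sigma$, the claim follows.

\begin{proof}[Proof of Lemma \ref{volLem} (1)]
The hypothesis $\Omega_n^\tau(x)\leq s$ implies that every $\sigma_i$ exceeds $\sigma=\tau e^{-s}$. So $E=E(x,\sigma)$ has dimension $d$. Let $P$ be the orthogonal projection onto $E$. By (\ref{cone}) and the choice of $\delta$,
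\begin{equation*}
\tfrac12|\hat y-\hat z|\leq|P\hat y-P\hat z|\leq|\hat y-\hat z|\quad\text{for }y,z\in B_n(x,\delta).
\end{equation*}
The points $P\hat y$ lie in a ball of radius $\delta\sqrt{n+1}\leq\sqrt{n+1}$ in $E$, which gives the upper bound.

For the lower bound, consider the map $y\mapsto P\hat y$ on the compact set $\{|\hat y-\hat x|\leq\delta\}\subset B_n(x,\delta)$. Let $B$ be the open ball of radius $\delta/2$ about $P\hat x$ in $E$. The map is injective, so by invariance of domain it is open on $\{|\hat y-\hat x|<\delta\}$. It sends $\{|\hat y-\hat x|=\delta\}$ outside $B$. Hence its image meets $B$ in a non-empty, relatively open and closed set, and therefore contains $B$. As $P$ does not increase volume, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{volLem} (2)]
We begin with a single refinement. We claim that if $\rho$ is small enough, independently of $n$, and $Y$ has $d_n$-diameter at most $\rho$, then for any $x\in Y$ the set $Y$ can be partitioned into at most
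\begin{equation}\label{oneStep}
\rho^{-d-m(x,\sqrt\rho)}\exp\bigl(\rho^{1/4}(n+1)\bigr)
\end{equation}
sets of $d_n$-diameter at most $\rho^{5/4}$.

Let $E=E(x,\sqrt\rho)$. For $y\in Y$, the vector $\hat y-\hat x$ has norm at most $\rho\sqrt{n+1}$. By (\ref{cone}), it lies within $C_0\rho^{3/2}\sqrt{n+1}$ of $E$. The ball of radius $\rho\sqrt{n+1}$ in $E$ is covered by at most $(3\rho^{-1/2})^{\dim E}\leq\rho^{-\dim E}$ balls of radius $\rho^{3/2}\sqrt{n+1}$. So $\hat y-\hat x$ is the sum of one of their centers and a vector $w$ with $|w|\leq2C_0\rho^{3/2}\sqrt{n+1}$.

Round each coordinate of $\sqrt N\rho^{-5/4}w$ to a nearest integer. Rounding at most doubles absolute values, so the resulting vector $k\in\Z^{N(n+1)}$ satisfies
\begin{equation*}
|k|^2\leq b:=16NC_0^2\rho^{1/2}(n+1).
\end{equation*}
The number of such integer vectors is at most
\begin{equation*}
\rho^{-b}\Bigl(\sum_{i\in\Z}\rho^{i^2}\Bigr)^{N(n+1)}\leq\exp\Bigl(b\log\frac1\rho+3N\rho(n+1)\Bigr)\leq\exp\bigl(\rho^{1/4}(n+1)\bigr)
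\end{equation*}
for small $\rho$. Two points with the same center and the same vector $k$ are at $d_n$-distance at most $\rho^{5/4}$. This proves the claim.

Now let $\eta_i=\eta^{(5/4)^i}$ and $u_i=\log(1/\eta_i)$. Choose $\eta\leq\tau^4$ so small that the claim holds for all $\rho\leq\eta$ and $\sum_{i\geq0}\eta_i^{1/4}\leq\e/4$. Fix an integer $s\geq1$, and let
\begin{equation*}
Z_s=\{x\in Z:\Omega_n^\tau(x)\leq s\},\qquad\delta=\tau e^{-s}/(2C_0).
\end{equation*}
Let $p\geq0$ be least with $\eta_p\leq\delta$. Starting from $Z_s$, apply the claim successively with $\rho=\eta_0,\dots,\eta_{p-1}$ to every non-empty set obtained so far. In each set, choose $x$ so as to minimize $m(x,\sqrt\rho)$. The result is a tree whose leaves partition $Z_s$ into sets of $d_n$-diameter at most $\delta$.

Let $y\in Z_s$. By (\ref{oneStep}) and the minimality of the chosen points, the logarithm of the product of the numbers of children along the branch leading to $y$ is at most
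\begin{equation}\label{branch}
d\sum_{i<p}u_i+\sum_{i<p}u_i\,m(y,\sqrt{\eta_i})+\frac\e4(n+1).
\end{equation}
The $u_i$ form a geometric sequence of ratio $5/4$, so $\sum_{i<p}u_i\leq5\log(1/\delta)$. A singular value $\sigma$ of $\cL_{y,n}$ contributes to the second sum only for those $i$ with $u_i<2\log(1/\sigma)$, and then $\sigma<\sqrt\eta\leq\tau^2$. Its total contribution is therefore at most
\begin{equation*}
10\log\frac1\sigma\leq10\log\Bigl(1+\frac{\tau^2}{\sigma^2}\Bigr).
\end{equation*}
Hence the second sum is at most $20\,\Omega_n^\tau(y)\leq20s$, and (\ref{branch}) is at most $(5d+20)s+\e n/2+O(1)$.

If the product of the numbers of children along every branch of a finite tree is at most $T$, then the tree has at most $T$ leaves, because the reciprocals of these products sum to $1$. Each leaf of our tree lies in a ball $B_n(y,\delta)$ with $y\in Z_s$. By part (1),
\begin{equation*}
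\vol_n(Z_s)\leq C'e^{(5d+20)s+\e n}=C'e^{(K-1)s+\e n},
\end{equation*}
with $C'$ independent of $s$, $n$, and $Z$. Splitting $Z$ according to the integer part of $\Omega_n^\tau$, we conclude that
\begin{equation*}
\int_ZJ_n\,e^{-K\Omega_n^\tau}\,dx\leq\sum_{s\geq1}e^{-K(s-1)}\vol_n(Z_s)\leq C'e^Ke^{\e n}.\qedhere
\end{equation*}
\end{proof}

\end{document}
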